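\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}

\begin{document}

\title{A global family of periodic exceptional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the exceptional domains bifurcating from the exterior of a straight cylinder in $\R^N$, $N\ge3$, are part of a global real analytic family. The family contains exactly one domain for each value in $(0,1)$ of the ratio between the smallest and the largest radius. As this ratio tends to zero, the necks pinch off and form Alt--Caffarelli cones. Up to similarity, the family contains every periodic exceptional domain with connected, cylindrically bounded complement and one neck per period. For $3\le N\le 6$ the condition on the necks cannot be dropped, because the family has infinitely many period doubling bifurcations.
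\end{abstract}
\maketitle

\section{Introduction and main results}

We study periodic exceptional domains in $\R^N$, $N\ge3$. Fix $\alpha\in(0,1)$. A domain $\Om\subsetneq\R^N$ of class $C^{2,\alpha}$ is \emph{exceptional} if there is $u\in C^2(\overline\Om)$ with
\begin{equation}\label{main}
\begin{cases}
\Delta u=0,\quad u>0&\text{in }\Om,\\
u=0,\quad |\nabla u|=1&\text{on }\partial\Om.
\end{cases}
\end{equation}
We call $u$ the \emph{roof function}. Extended by zero, it is an entire solution of the one-phase Bernoulli problem \cite{AC}. The notion is due to Hauswirth, H\'elein and Pacard \cite{HHP}. Planar exceptional domains of finite connectivity were classified by Traizet \cite{Tr}, following work of Khavinson, Lundberg and Teodorescu \cite{KLT}. In higher dimensions, Liu, Wang and Wei \cite{LWW} found a catenoid-like example, whose uniqueness and nondegeneracy were recently proved in \cite{LWWY}.

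The domains of interest here are
\[
\Om_\vp:=\{(z,t)\in\R^{N-1}\times\R:\ |z|>\vp(t)\},
\]
where the \emph{profile} $\vp$ is positive and periodic. Constant profiles give exceptional domains. Minlend, Weth and Wu \cite[Theorem 1.1]{MWW} proved for $N\ge4$ that a branch of nonconstant profiles $1+s\cos(2\pi t/T_s)+o(s)$, with $|s|$ small, bifurcates from them. The case $N=3$ had been treated by Fall, Minlend and Weth \cite{FMW} with a different method. Basulto and Kamburov \cite{BK} have since given another construction, which also applies to other product solutions. All these results are local. They do not say how far the branch extends, where it ends, or whether there are other such domains.

To state our results, we normalise the period to be $2\pi$. Let $\rho_*$ be the unique positive solution of
\[
\rho\,K_{(N-1)/2}(\rho)=(N-2)\,K_{(N-3)/2}(\rho),
\]
where $K$ denotes the modified Bessel function of the second kind (see Appendix~\ref{appB}). Let $\kappa_N$ be the unique $\kappa>0$ for which the band $\{|z|>\kappa|t|\}\cap\mathbb S^{N-1}$ has first Dirichlet eigenvalue $N-1$. The set $\{|z|>\kappa_N|t|\}$ is the axially symmetric \emph{Alt--Caffarelli cone} \cite{AC,CJK}.

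\begin{Theorem}\label{T1}
Let $N\ge3$.
\begin{itemize}
\item[(i)] For every $a\in(0,1)$ there is exactly one even, $2\pi$-periodic profile $\vp_a$ such that $\vp_a$ is nondecreasing on $[0,\pi]$, $\vp_a(0)=a\,\vp_a(\pi)$, and $\Om_{\vp_a}$ is exceptional. The curve $a\mapsto\vp_a\in C^{2,\alpha}(\R)$ is real analytic, and with $C=C(N)$ we have
\[
C^{-1}(a+t)\le\vp_a(t)\le C(a+t),\qquad 0<\vp_a'(t)\le C\qquad\text{for }0<t<\pi.
\]
\item[(ii)] As $a\to1$, we have $\vp_a\to\rho_*$ in $C^{2,\alpha}(\R)$.
\item[(iii)] Every sequence $a_k\to0$ has a subsequence along which $\vp_{a_k}\to\vp_0$ uniformly and the roof functions converge locally uniformly to a function $u_0$. The function $\vp_0$ is positive and smooth outside $2\pi\Z$, the function $u_0$ solves \eqref{main} in $\Om_{\vp_0}$ classically except at the points of $\{0\}\times2\pi\Z$, and
\[
\vp_0(t)=\kappa_N|t|+o(|t|)\qquad\text{as }t\to0.
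\]
\end{itemize}
\end{Theorem}

Uniqueness holds without any symmetry assumption.

\begin{Theorem}\label{T2}
Let $N\ge3$, and let $\Om$ be an exceptional domain which is periodic in $t$ and whose complement is connected and contained in a cylinder $\{|z|\le R\}$. Then, after a translation, $\Om=\Om_\vp$ for a periodic profile $\vp$. If $\vp$ has exactly one local minimum point per period, then $\Om$ is obtained from $\Om_{\vp_a}$, $a=\min\vp/\max\vp$, by a dilation and a translation.
\end{Theorem}

In particular, the nontrivial domains of \cite{FMW,MWW} near the cylinder are, up to similarity, the members of our family with $a$ close to $1$. The bifurcation period $T_*$ of \cite{MWW} is $2\pi/\rho_*$.

By analogy with Delaunay's surfaces, one might expect that the condition on the local minima is superfluous. This is false in low dimensions.

\begin{Theorem}\label{T3}
Let $3\le N\le6$. There is a sequence $a_j\to0$ such that each $\vp_{a_j}$ is a limit in $C^{2,\alpha}(\R)$ of even, $4\pi$-periodic profiles $\psi$ with the following properties: $\Om_\psi$ is exceptional, the local minimum points of $\psi$ are the points of $2\pi\Z$, and $\psi(0)\neq\psi(2\pi)$.
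\end{Theorem}

Theorem~\ref{T3} comes from the instability of the Alt--Caffarelli cone for $N\le6$, which goes back to \cite{CJK}. For $N=7$ this cone is minimising \cite{DJ}. We leave two questions open: whether the condition on the minima can be dropped for $N\ge7$, and whether the limit $\vp_0$ in Theorem~\ref{T1}(iii) is independent of the subsequence.

We mention some related global results. For Serrin's equation $\Delta u+2=0$ in the plane, a global unduloidal family was constructed by Cerezo, Fern\'andez and Mira \cite{CFM}, and its uniqueness was proved by Hauswirth and Mira \cite{HM}. The authors of \cite{CFM} suggest that higher dimensional bifurcation branches have a similar global structure. Delaunay solutions of the boundary Yamabe equation were classified by Jin, Liao and Xiong \cite{JLX} and by Bogo \cite{Bo}. As in \cite{Bo}, we use continuation in the size of the neck, but our nondegeneracy argument is different. Subtracting a dilation field from a Jacobi field is also a step in \cite{LWWY}. The deduction of subharmonic bifurcation from an unbounded Morse index is modelled on the work of Buffoni, Dancer and Toland \cite{BDT} on Stokes waves.

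The paper proceeds as follows. In Section~\ref{S2} we derive the symmetries of the roof function by the moving plane method. Section~\ref{S3} contains a priori estimates that are uniform in $a$. They rest on the stability of a half period. In Section~\ref{S4} we write the problem as an analytic operator equation, in the same way for all $N\ge3$. The key step is in Section~\ref{S5}: the ratio $a$ is a regular parameter at every monotone solution, since otherwise two nodal lines that cannot meet would have to cross. The theorems are proved in Section~\ref{S6}. Two appendices record the known results that we use.

\section{The roof function and its symmetries}\label{S2}

Throughout, we put
\[
m=N-2,\qquad r=|z|,\qquad G(r)=\int_1^r s^{-m}\,ds .
\]
Rotationally invariant functions and sets are identified with functions and sets in the $(r,t)$ half-plane. If $v(r,t)$ is harmonic and $t$-periodic for large $r$ and grows at most logarithmically, separation of variables gives
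\begin{equation}\label{exp}
v=A+B\,G(r)+O(e^{-cr})\qquad\text{as }r\to\infty
\end{equation}
for some $c>0$, and this expansion may be differentiated. We call $B$ the \emph{flux} of $v$.

Let $\Om$ be exceptional. By (A1) in Appendix~\ref{appA}, $\partial\Om$ and $u$ are real analytic. On $\partial\Om$, let $\nu=\nabla u$ be the inner unit normal and let $H=\operatorname{div}_{\partial\Om}\nu$. Differentiating $|\nabla u|=1$ tangentially and using $0=\Delta u=u_{\nu\nu}+H$, we get
\begin{equation}\label{hess}
D^2u\,\nu=-H\nu\qquad\text{on }\partial\Om.
\end{equation}

\begin{Lemma}\label{roof}
Let $\Om$ be exceptional and $t$-periodic, with complement contained in a cylinder $\{r\le R\}$. Then the roof function is unique, and so it has all the symmetries of $\Om$. There are $A\in\R$ and $B>0$ such that $u-A-BG(r)\to0$ and $\nabla u\to0$ uniformly as $r\to\infty$. Moreover, $|\nabla u|\le1$ and $H\ge0$.
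\end{Lemma}

\begin{proof}
Extended by zero, $u$ solves $\Delta u=\sigma$, where $\sigma$ is the surface measure of $\partial\Om$. The periodic fundamental solution of $\Delta$ is a positive multiple of $G(r)$, up to a constant and to terms that decay exponentially in $r$. Its convolution $U$ with one period of $\sigma$ is continuous and periodic, solves $\Delta U=\sigma$, and has the stated asymptotics.

The entire harmonic function $u-U$ is bounded below by $-c\log(2+|x|)$ for some $c$. It is therefore a constant, which is determined by $u=0$ on $\partial\Om$. The maximum principle for $|\nabla u|^2$ gives $|\nabla u|\le1$, and then $H=-\partial_\nu|\nabla u|\ge0$ by \eqref{hess}.
\end{proof}

The next lemma is the final step in Serrin's moving plane argument \cite{Se}.

\begin{Lemma}\label{refl}
Let $\Om$ be exceptional. Let $\cR$ be the reflection in the boundary of an open half-space $V$, and let $P\in\partial\Om\cap\overline V$. Suppose that, near $P$, $\cR$ maps $\Om\cap V$ into $\Om$ and $u\circ\cR\ge u$ in $\Om\cap V$. Suppose also that either $P\in V$ and $\cR P\in\partial\Om$, or $P\in\partial V$ and $\nu(P)$ is parallel to $\partial V$. Then $\cR\Om=\Om$.
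\end{Lemma}

\begin{proof}
In both cases $v=u\circ\cR-u$ and $\nabla v$ vanish at $P$. In the second case, let $e$ be the inner unit normal of $V$. Since $v$ is odd under $\cR$ and $u_{e\nu}(P)=0$ by \eqref{hess}, the second derivative of $v$ at $P$ in the direction $\nu+e$ vanishes too. By Hopf's lemma or by (A3), $v$ vanishes on an open set. Hence it vanishes on a component $O$ of $\Om\cap\cR\Om$.

At a point of $\partial O$, one of $u$ and $u\circ\cR$ vanishes, and so both do. Thus $O$ is open and closed in $\Om$. It follows that $\Om=O\subset\cR\Om$.
\end{proof}

The following two propositions adapt arguments of Reichel \cite{Re} for exterior domains and of Constantin and Escher \cite{CE} for water waves, respectively.

\begin{Proposition}\label{rot}
Under the assumptions of the first part of Theorem~\ref{T2}, a translate of $\Om$ has the form $\Om_\vp$ with a real analytic, periodic profile $\vp$.
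\end{Proposition}

\begin{proof}
Let $E=\R^N\setminus\Om$. Fix a unit vector $e\in\R^{N-1}\times\{0\}$, and let $\cR_\lambda$ be the reflection in $\Pi_\lambda=\{x\cdot e=\lambda\}$. We decrease $\lambda$ from $\max_E x\cdot e$. Since $E$ is compact modulo the period, there is, as in \cite{Se}, a first value $\lambda$ at which either the reflected cap $\cR_\lambda(E\cap\{x\cdot e>\lambda\})$ touches $\partial E$ outside $\Pi_\lambda$, or $\Pi_\lambda$ is orthogonal to $\partial E$ at some point. Up to and including this value, the reflected caps lie in $E$.

At this value, $u\circ\cR_\lambda-u$ is harmonic and periodic in $\Om\cap\{x\cdot e<\lambda\}$ and nonnegative on the boundary. By Lemma~\ref{roof} it tends to zero as $r\to\infty$. Hence it is nonnegative, and Lemma~\ref{refl} gives $\cR_\lambda E=E$. By the choice of $\lambda$, the set $E$ is convex in the direction $e$, and $\nu\cdot e\ne0$ on $\partial E\setminus\Pi_\lambda$.

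All these hyperplanes of symmetry contain the barycentre of one period of $E$, which we move to the $t$-axis. Then the nonempty sections of $E$ with $t$ constant are balls centred on the axis. No section is empty, since $E$ is connected and periodic. So the axis lies in $E$. It cannot meet $\partial E$, for it would be normal to $\partial E$ there and would enter $\Om$. Hence $\nu\cdot(z,0)\ne0$ everywhere on $\partial E$, and the claim follows.
\end{proof}

\begin{Proposition}\label{even}
Let $\Om_\vp$ be exceptional, where $\vp$ is $2\pi$-periodic and has exactly one local minimum point per period. Then a translate of $\vp$ is even and increasing on $[0,\pi]$.
\end{Proposition}

\begin{proof}
Since $\vp$ is analytic, we may assume that it increases strictly on $[0,t_1]$ and decreases strictly on $[t_1,2\pi]$. For $s$ in the range of $\vp$, write
\[
\{\vp\ge s\}\cap[0,2\pi]=[c(s)-\ell(s),\,c(s)+\ell(s)].
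\]
The function $c$ is continuous, with values in $[t_1/2,t_1/2+\pi]$. Let $\lambda=\min c=c(s_*)$, so that $\lambda\le c\le\lambda+\pi$.

On the circle $\R/2\pi\Z$, every $t\in[\lambda,\lambda+\pi]$ is at least as close to each $c(s)$ as $2\lambda-t$ is. Hence $\vp(2\lambda-t)\le\vp(t)$ for these $t$, and the maximum principle gives
\[
u(r,2\lambda-t)\ge u(r,t)\qquad\text{in }\Om_\vp\cap\{\lambda<t<\lambda+\pi\}.
\]
For $t_*=\lambda+\ell(s_*)$ we have $\vp(t_*)=\vp(2\lambda-t_*)=s_*$. If $t_*$ equals $\lambda$ or $\lambda+\pi$, then $s_*$ is an extreme value and $\vp'(t_*)=0$. In all cases Lemma~\ref{refl} applies at $(s_*,t_*)$, with the reflection in $t=\lambda$ or in $t=\lambda+\pi$.

Thus $\vp$ is even about $\lambda$. This reflection fixes the unique minimum point and the unique maximum point on the circle. So these points are $\lambda$ and $\lambda+\pi$, in some order.
\end{proof}

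\section{A priori estimates for monotone profiles}\label{S3}

Let $\cM$ be the set of pairs $(B,\vp)$ such that $\vp$ is a nonconstant, even, $2\pi$-periodic profile, nondecreasing on $[0,\pi]$, the domain $\Om_\vp$ is exceptional, and $B$ is the flux of its roof function. For $(B,\vp)\in\cM$ we put
\[
\mathfrak a(\vp)=\frac{\vp(0)}{\vp(\pi)}\in(0,1),\qquad S=\{(r,t):0<t<\pi,\ r>\vp(t)\}.
\]
The boundary of $S$ consists of the closed arc $\Gamma=\{r=\vp(t),\ 0\le t\le\pi\}$ and two closed half-lines $\Sigma_0\subset\{t=0\}$ and $\Sigma_1\subset\{t=\pi\}$. These half-lines meet $\Gamma$ orthogonally at points $P_0$ and $P_1$.

Integrals over $S$ are taken with respect to $r^m\,dr\,dt$, and integrals over $\Gamma$ with respect to $r^m\,ds$, where $s$ is arclength. With $\theta=\arctan\vp'$, we have on $\Gamma$
\begin{equation}\label{geom}
(u_r,u_t)=(\cos\theta,-\sin\theta),\qquad H=\Bigl(\frac m\vp-\theta'\Bigr)\cos\theta,\qquad dt=\cos\theta\,ds.
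\end{equation}
The divergence theorem gives $B=\frac1\pi\int_\Gamma1$.

A \emph{Jacobi field} is a function $v(r,t)\in C^2(\overline{\Om_\vp})$ with
\[
\Delta v=0\quad\text{in }\Om_\vp,\qquad \partial_\nu v+Hv=0\quad\text{on }\partial\Om_\vp .
\]
By \eqref{hess}, the functions
\[
w=-u_t,\qquad Z_\tau=u-ru_r-(t-\tau)u_t\quad(\tau\in\R)
\]
are Jacobi fields. The associated quadratic form is
\[
Q(f)=\int_S|\nabla f|^2-\int_\Gamma Hf^2 .
\]

\begin{Lemma}\label{stab}
Let $(B,\vp)\in\cM$. Then $w>0$ in $\overline S\setminus(\Sigma_0\cup\Sigma_1)$, $\vp'>0$ on $(0,\pi)$, and $\vp''(0)>0>\vp''(\pi)$. Moreover, $Q(f)>0$ for every compactly supported Lipschitz function $f\not\equiv0$ on $\overline S$ that vanishes on $\Sigma_0\cup\Sigma_1$.
\end{Lemma}

\begin{proof}
The function $w$ vanishes on $\Sigma_0\cup\Sigma_1$ and at infinity, and $w=\sin\theta\ge0$ on $\Gamma$. As $\vp$ is not constant, $w>0$ in $S$. At a zero of $w$ in $\Gamma\setminus\{P_0,P_1\}$ we would have $\partial_\nu w=-Hw=0$, contrary to Hopf's lemma. This proves the first two claims.

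Suppose that $\vp''$ vanishes at a corner $P_j$. Then $w_t(P_j)=0$. Differentiating $\partial_\nu w+Hw=0$ along $\Gamma$ gives $w_{rt}(P_j)=0$. Since $w$ is odd about $\Sigma_j$, all its derivatives of order at most two vanish at $P_j$. This contradicts (A3).

If $f$ vanishes near $\Sigma_0\cup\Sigma_1$, testing the equation for $w$ with $f^2/w$ gives $Q(f)=\int_Sw^2|\nabla(f/w)|^2$. In general we apply this to $(|f|-\varepsilon)_+$. By Fatou's lemma, $Q(f)\ge\int_Sw^2|\nabla(|f|/w)|^2$. The right-hand side is positive because $f\not\equiv0$ has compact support.
\end{proof}

\begin{Proposition}\label{est}
There are constants $C=C(N)$ and $C_k=C(N,k)$ such that, for all $(B,\vp)\in\cM$ and $t\in[0,\pi]$,
\begin{gather}
t/C\le\vp(t)\le\vp(0)+(m+1)t,\label{e1}\\
|\vp^{(k)}(t)|\le C_k\,\vp(t)^{1-k}\quad(k\ge1),\label{e2}\\
1/C\le\vp(\pi)\le C.\label{e3}
\end{gather}
\end{Proposition}

\begin{proof}
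\emph{Step 1: the upper bound in \eqref{e1}.} We apply the divergence theorem to $\nabla u$ in $S\cap\{r<\vp(t)\}$. Using $ds\ge dr$ and $u_r\le1$, we obtain
\[
\frac{\vp(t)^{m+1}-\vp(0)^{m+1}}{m+1}\le\int_{\Gamma\cap\{r<\vp(t)\}}1=\vp(t)^m\int_0^tu_r(\vp(t),\tau)\,d\tau\le\vp(t)^m\,t .
\]
The left-hand side is at least $\vp(t)^m(\vp(t)-\vp(0))/(m+1)$, and the bound follows.

\emph{Step 2: the lower bound in \eqref{e1}.} The infimum of $\int_1^\infty g'^2r^m\,dr$ over compactly supported Lipschitz functions with $g(1)=1$ is $1/G(\infty)=m-1$. Hence we can fix $\delta>0$ and such a function $g$, both depending only on $N$, with
\[
g=r^{-m/2}\ \text{ on }[1,1+\delta],\qquad\int_1^\infty g'^2r^m\,dr\le m-\tfrac12,\qquad\frac m{1+\delta}\ge m-\tfrac14 .
\]
We claim that an interval $I\subset[0,\pi]$ on which $\lambda\le\vp\le(1+\delta)\lambda$ has length $\ell\le C\lambda$.

The positivity of $Q$ is invariant under dilations, so we may rescale to $\lambda=1$. Let $\xi$ be the first Dirichlet eigenfunction of $I$, with maximum $1$ and extended by zero, and let $f=g(r)\xi(t)$. Then
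\[
\int_S|\nabla f|^2\le\bigl(m-\tfrac12\bigr)\frac\ell2+\frac C\ell.
\]
By \eqref{geom} and $0\le\theta<\pi/2$,
\[
\int_\Gamma Hf^2=\int_I\Bigl(\frac m\vp\,\xi^2+2\theta\xi\xi'\Bigr)dt\ge\bigl(m-\tfrac14\bigr)\frac\ell2-\frac\pi2 .
\]
Lemma~\ref{stab} now gives $\ell/8\le\pi/2+C/\ell$, which proves the claim. Applying it with $\lambda=(1+\delta)^{-j}\vp(t)$, $j\ge1$, and summing over $j$, we get $t\le C_0\vp(t)$ with $C_0=C_0(N)$.

\emph{Step 3: proof of \eqref{e2}.} By \eqref{geom} and Lemma~\ref{roof},
\begin{equation}\label{mon}
(\vp^m\cos\theta)'=\vp^m\vp'H\ge0\qquad\text{on }[0,\pi].
\end{equation}
Let $M=\max\{2,4(m+1)C_0\}$. If $\vp(t)\le M\vp(0)$, then \eqref{mon} gives $\cos\theta(t)\ge M^{-m}$.

Otherwise there is $t_1\in(0,t)$ with $\vp(t_1)=\vp(t)/M$. By Steps 1 and 2,
\[
t\ge\frac{\vp(t)}{2(m+1)},\qquad t_1\le\frac{\vp(t)}{4(m+1)} .
\]
So $\vp'(t_2)\le4(m+1)$ for some $t_2\in(t_1,t)$, and \eqref{mon} gives $\cos\theta(t)\ge M^{-m}\cos\theta(t_2)$. In both cases $|\vp'|\le C$.

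Write $z=(z_1,z')$. In a ball of radius $\vp(t)/C$ about the point $(\vp(t)e_1,t)$, the domain is given by $z_1>(\vp^2-|z'|^2)^{1/2}$. This is a graph with Lipschitz constant at most $C$. After rescaling, (A2) gives \eqref{e2} for all $k$.

\emph{Step 4: proof of \eqref{e3}.} The lower bound follows from \eqref{e1}, and so does the upper bound if $\mathfrak a(\vp)\le1/2$. If $\mathfrak a(\vp)\ge1/2$, then $H\le C/\vp(\pi)$ by \eqref{e2}.

The sections of $S$ with $r$ constant are intervals of length at most $\pi$ starting on $\Sigma_0$, where $w=0$. Thus $\|w\|_{L^2(S)}\le2\|\nabla w\|_{L^2(S)}$. Since $w$ decays exponentially and $|\nabla u|\le1$, we have
\[
\int_\Gamma w^2=-\int_S\nabla u\cdot\nabla(w^2)\le4\int_S|\nabla w|^2=4\int_\Gamma Hw^2\le\frac C{\vp(\pi)}\int_\Gamma w^2 .
\]
Hence $\vp(\pi)\le C$.
\end{proof}

\section{Formulation as a nonlinear operator equation}\label{S4}

For $p\in\{1,2\}$, let $X_p$ and $Y_p$ be the spaces of even, $2\pi p$-periodic functions in $C^{2,\alpha}(\R)$ and $C^{1,\alpha}(\R)$, respectively. In this section, all functions on $\Om_\vp$ depend only on $(r,t)$ and are even and $2\pi p$-periodic in $t$. Functions on $\partial\Om_\vp$ are regarded as functions of $t$.

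Fix a positive $\vp\in X_p$ and $R>\max\vp+1$. Let $\mathcal E$ be the space of functions with finite $C^{2,\alpha}(\overline{\Om_\vp})$ norm that are harmonic in $\{r>R\}$ and have flux zero. Let $\mathcal E'$ be the space of $C^{0,\alpha}(\overline{\Om_\vp})$ functions that vanish for $r\ge R$.

\begin{Lemma}\label{iso}
The maps $v\mapsto(\Delta v,v|_{\partial\Om_\vp})$ and $v\mapsto(\Delta v,(v-\partial_\nu v)|_{\partial\Om_\vp})$ are isomorphisms from $\mathcal E$ onto $\mathcal E'\times X_p$ and $\mathcal E'\times Y_p$, respectively.
\end{Lemma}

\begin{proof}
Injectivity follows from \eqref{exp} by integration by parts. Consider the Hilbert space of locally $H^1$ functions for which $\int|\nabla v|^2+\int_{\partial\Om_\vp}v^2$, taken over one period, is finite. The Lax--Milgram theorem gives a weak solution of either problem in this space.

Finite energy excludes the exponentially growing modes, so \eqref{exp} holds. Testing with a function of $r$ that vanishes for $r\le R$ and equals $1$ for large $r$ shows that the flux is zero. Schauder estimates then give $v\in\mathcal E$.
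\end{proof}

For $B>0$ there is therefore a unique harmonic function $u_{B,\vp}\in BG+\mathcal E$ that vanishes on $\partial\Om_\vp$. It increases in $r$ for large $r$, so it is positive by the maximum principle. We define
\[
F:(0,\infty)\times\{\vp\in X_p:\vp>0\}\to Y_p,\qquad F(B,\vp)(t)=|\nabla u_{B,\vp}|(\vp(t),t)-1 .
\]
By Lemma~\ref{roof}, $\Om_\vp$ is exceptional with flux $B$ if and only if $F(B,\vp)=0$.

\begin{Lemma}\label{lin}
The map $F$ is real analytic. If $F(B,\vp)=0$, then
\begin{equation}\label{DF}
DF(B,\vp)(b,\xi)=\partial_\nu v+Hv,
\end{equation}
where $v\in bG+\mathcal E$ is the harmonic function with $v=-u_r\xi$ on $\partial\Om_\vp$. Moreover, $D_\vp F(B,\vp):X_p\to Y_p$ is then Fredholm of index zero.
\end{Lemma}

\begin{proof}
Let $\chi\in C_c^\infty(-1,1)$ be equal to $1$ near $0$. For small $\xi\in X_p$, the map
\[
\Psi(r,t)=\bigl(r+\chi(r-\vp(t))\,\xi(t),\,t\bigr)
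\]
is a diffeomorphism from $\Om_\vp$ onto $\Om_{\vp+\xi}$, equal to the identity for $r\ge R$. The pulled back Laplacian $L_\xi$ has coefficients in $C^{0,\alpha}$ that depend analytically on $\xi$.

We have $u_{B,\vp+\xi}\circ\Psi=BG+y$, where $y\in\mathcal E$ solves $L_\xi y=-BL_\xi G\in\mathcal E'$ with $y=-BG$ on $\partial\Om_\vp$. By Lemma~\ref{iso}, $y$ depends analytically on $(B,\xi)$. So does $F$, because the gradient does not vanish on the boundary by Hopf's lemma.

Now let $F(B,\vp)=0$, so that $\vp$ and $u=u_{B,\vp}$ are smooth. The derivative $v$ of $u_{B+\varepsilon b,\vp+\varepsilon\xi}$ at $\varepsilon=0$ is harmonic and belongs to $bG+\mathcal E$. Differentiating the Dirichlet condition gives $v=-u_r\xi$ on the boundary. The derivative of $F$ is $\partial_\nu v+\xi\,\partial_\nu u_r$, and $\partial_\nu u_r=-Hu_r$ by \eqref{hess}. This proves \eqref{DF}.

Finally, let $\Lambda f=-\partial_\nu\hat f$, where $\hat f\in\mathcal E$ is the harmonic extension of $f$. Then $D_\vp F(B,\vp)\xi=(\Lambda-H)(u_r\xi)$, and $u_r$ is smooth and positive on the boundary. By Lemma~\ref{iso}, $\Lambda+1:X_p\to Y_p$ is an isomorphism. The operator $\Lambda-H$ is a compact perturbation of it.
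\end{proof}

\section{Study of the linearised operator}\label{S5}

We fix $(B,\vp)\in\cM$. An \emph{arc in $S$} is a simple arc whose endpoints lie on $\partial S$ (they may coincide) and whose other points lie in $S$.

\begin{Lemma}\label{nodal}
Let $v\not\equiv0$ be a Jacobi field.
\begin{itemize}
\item[(i)] The function $v$ does not vanish identically on any arc in $S$ with both endpoints on $\Gamma$.
\item[(ii)] Let $j\in\{0,1\}$. Suppose that $v$ is even about $t=j\pi$, that $v(P_j)=0$, and that $v-A'-B'G(r)\to0$ uniformly in $S$ as $r\to\infty$, for some constants $A',B'$. Then $v$ vanishes on an arc in $S$ that joins $P_j$ to $\Sigma_{1-j}\setminus\{P_{1-j}\}$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Such an arc, together with a part of $\Gamma$, bounds a bounded domain $D\subset S$. The function $f=v1_D$ is Lipschitz on $\overline S$ and vanishes on $\Sigma_0\cup\Sigma_1$. It is nontrivial because $v$ is analytic. Testing the equation for $v$ with $f$ gives $Q(f)=0$, contrary to Lemma~\ref{stab}.

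(ii) Let $j=0$; the other case is the same. At $P_0$ we have $v_t=0$ and $v_r=-Hv=0$. The leading Taylor polynomial of $v$ at $P_0$ is harmonic by (A4), and it is even in $t$. It is therefore a multiple of $\operatorname{Re}(r-\vp(0)+it)^k$ with $k\ge2$. This polynomial changes sign across the ray at angle $\pi/(2k)$ from $\Sigma_0$, which points into $S$. Hence a nodal arc of $v$ leaves $P_0$ into $S$.

By (A4), we can follow the zero set until our path meets itself in $S$, or reaches $\partial S$, or else tends to infinity. We exclude all outcomes but one.
\begin{itemize}
\item It cannot meet itself, by the maximum principle.
\item It cannot reach $\Gamma$, by (i).
\item If it reaches $\Sigma_0\setminus\{P_0\}$, then the path and its mirror image in $t=0$ bound a bounded subdomain of $\Om_\vp$. The function $v$ vanishes on its boundary, and so $v\equiv0$.
\item If it tends to infinity, then $A'+B'G(r)\to0$. So $v\to0$ uniformly in $S$. The maximum principle in the region between the path and its mirror image again gives $v\equiv0$.
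\end{itemize}
Hence the path reaches $\Sigma_1\setminus\{P_1\}$.
\end{proof}

\begin{Proposition}\label{nondeg}
At every $(B,\vp)\in\cM$, the derivative of the map $(F,\mathfrak a)$ is an isomorphism from $\R\times X_1$ onto $Y_1\times\R$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lin}, the derivative is Fredholm of index zero. Let $(b,\xi)$ lie in its kernel. Then the function $v$ in \eqref{DF} is a Jacobi field, even about $t=0$ and about $t=\pi$, and
\[
\frac{\xi(0)}{\vp(0)}=\frac{\xi(\pi)}{\vp(\pi)}=:c .
\]
Consider the Jacobi fields $v_0=v-cZ_0$ and $v_1=v-cZ_\pi$. The field $v_j$ is even about $t=j\pi$. It vanishes at $P_j$, because $v(P_j)=-\xi(j\pi)$ and $Z_{j\pi}(P_j)=-\vp(j\pi)$. By \eqref{exp} and the identity $rG'(r)=1-(m-1)G(r)$, it has the asymptotics required in Lemma~\ref{nodal}(ii). Furthermore,
\begin{equation}\label{diff}
v_1-v_0=c\pi w .
\end{equation}

Suppose that neither $v_0$ nor $v_1$ vanishes identically. By Lemma~\ref{nodal}(ii), $v_0$ vanishes on an arc $\gamma_0$ in $S$ from $P_0$ to $\Sigma_1\setminus\{P_1\}$. Likewise, $v_1$ vanishes on an arc $\gamma_1$ in $S$ from $P_1$ to $\Sigma_0\setminus\{P_0\}$. The endpoints of the two arcs alternate along $\partial S$, so the arcs meet at a point of $S$.

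Since $w>0$ at this point, \eqref{diff} gives $c=0$, that is, $v_0=v_1=v$. But then $v$ vanishes on $\gamma_0\cup\gamma_1$, which contains an arc in $S$ from $P_0$ to $P_1$. This contradicts Lemma~\ref{nodal}(i).

Hence $v=cZ_\tau$ for $\tau=0$ or $\tau=\pi$. Now $v$ is $2\pi$-periodic, whereas $Z_\tau(r,t+2\pi)-Z_\tau(r,t)=2\pi w\not\equiv0$. So $c=0$ and $v\equiv0$, which gives $b=0$ and $\xi=0$.
\end{proof}

Next we consider perturbations with doubled period. We have $X_2=X_1\oplus X^-$ and $Y_2=Y_1\oplus Y^-$, where $X^-$ and $Y^-$ consist of the functions with $\xi(t+2\pi)=-\xi(t)$. For $\xi\in X^-$ and $b=0$, the function $v$ in \eqref{DF} is antiperiodic too. Hence it vanishes on $\Sigma_1$ and decays exponentially. Thus $D_\vp F(B,\vp)$ restricts to an operator $\cJ:X^-\to Y^-$, which is Fredholm of index zero by the proof of Lemma~\ref{lin}.

By \eqref{geom} and Green's formula, $\cJ$ is symmetric in $L^2((0,\pi),\vp^m\,dt)$, and
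\[
\int_0^\pi\xi\,\cJ\xi\,\vp^m\,dt=Q(v).
\]
The equation $\cJ\xi=\mu\xi$ is the Steklov problem $-\partial_\nu v-Hv=\mu v/u_r$ on $\Gamma$, with a Neumann condition on $\Sigma_0$ and a Dirichlet condition on $\Sigma_1$. Its eigenvalues $\mu_1\le\mu_2\le\dots\to\infty$ are given by
\begin{equation}\label{minmax}
\mu_j=\inf_V\ \max_{f\in V\setminus\{0\}}\ \frac{Q(f)}{\int_\Gamma f^2/u_r}.
\end{equation}
Here $V$ runs through the spaces of compactly supported Lipschitz functions on $\overline S$ that vanish on $\Sigma_1$, such that both $V$ and its space of traces on $\Gamma$ have dimension $j$.

\begin{Lemma}\label{simple}
If $\xi\in\ker\cJ$ and $\xi(0)=0$, then $\xi=0$. In particular, $\dim\ker\cJ\le1$.
\end{Lemma}

\begin{proof}
Otherwise, by Lemma~\ref{nodal}(ii), the Jacobi field $v\not\equiv0$ vanishes on an arc in $S$ from $P_0$ to $\Sigma_1\setminus\{P_1\}$. Take the unbounded part of $S$ cut off by this arc, and reflect it across $\Sigma_0$. The function $v$ vanishes on the boundary of the resulting domain and at infinity. So $v\equiv0$, a contradiction.
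\end{proof}

\section{Proof of the main results}\label{S6}

\subsection*{Proof of Theorem~\ref{T1}(i) and (ii)}
By Proposition~\ref{nondeg} and the analytic inverse function theorem, near each point of $\cM$ the zero set of $F$ is an analytic arc parametrised by $\mathfrak a$. The strict inequalities in Lemma~\ref{stab} show that this arc, after shrinking, lies in $\cM$.

By Proposition~\ref{est} and the formula $B=\frac1\pi\int_\Gamma1$, each set $\cM\cap\{\mathfrak a\ge a_0\}$ with $a_0>0$ is relatively compact in the domain of $F$. A limit point of such a set lies in $\cM$ unless its profile is constant. Hence $\mathfrak a:\cM\to(0,1)$ is a proper local homeomorphism. The number $n$ of points in a fibre is therefore finite and independent of $a$. We show that $n=1$ by letting $a\to1$.

For $\rho>0$ and small $f\in X_1$, put $\widetilde F(\rho,f)=F(\rho^m,\rho+f)$. Then $\widetilde F(\rho,0)=0$. By \eqref{DF},
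\[
D_f\widetilde F(\rho,0)\,1=-\frac m\rho,\qquad D_f\widetilde F(\rho,0)\cos(jt)=\frac{h(j\rho)-m}\rho\,\cos(jt)\quad(j\ge1),
\]
where $h$ is the function of Appendix~\ref{appB}. This operator is Fredholm of index zero, so it is invertible unless $\rho=\rho_*/j$ for some $j\ge1$. In that case its kernel is spanned by $\cos(jt)$, and its range consists of the functions orthogonal to $\cos(jt)$. The transversality condition holds because $h'(\rho_*)>0$.

By the Crandall--Rabinowitz theorem \cite[Theorem 1.7]{CR}, the zeros of $\widetilde F$ near $(\rho_*/j,0)$ with $f\neq0$ are exactly those with $s\ne0$ on a smooth curve
\begin{equation}\label{curve}
s\mapsto\bigl(\rho(s),\,-s(\cos(jt)+y_s)\bigr),\qquad \rho(0)=\rho_*/j,\quad y_0=0 .
\end{equation}
For small $s\ne0$, the corresponding profile is nondecreasing on $[0,\pi]$ if and only if $j=1$ and $s>0$. For $j=1$, the ratio $\mathfrak a$ is a smooth function of $s$, with value $1$ and derivative $-2/\rho_*$ at $s=0$. Thus every $a<1$ close to $1$ is attained exactly once on this half-branch.

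Conversely, let $(B_k,\vp_k)\in\cM$ with $\mathfrak a(\vp_k)\to1$. By compactness, along a subsequence $\vp_k$ tends to a positive constant $\rho$ in $X_1$, and $B_k\to\rho^m$. The implicit function theorem forces $\rho=\rho_*/j$ for some $j$. So the subsequence eventually lies on the curve \eqref{curve}, with $j=1$ and $s>0$.

Hence $n=1$, and (ii) holds. The estimates in (i) follow from Lemma~\ref{stab} and Proposition~\ref{est}. \qed

\subsection*{Proof of Theorem~\ref{T1}(iii)}
Let $u_k$ be the roof function of $\Om_{\vp_{a_k}}$, extended by zero. It satisfies $|\nabla u_k|\le1$. By Proposition~\ref{est}, along a subsequence $\vp_{a_k}\to\vp_0$ uniformly and $u_k\to u_0$ locally uniformly, with $t/C\le\vp_0(t)\le Ct$ on $[0,\pi]$.

Away from $\{0\}\times2\pi\Z$, the profiles converge smoothly by \eqref{e2}. By Schauder estimates, so do the functions $u_k$, up to the boundary, once the boundary is flattened. Thus $u_0\ge0$ is harmonic in $\Om_{\vp_0}$ and satisfies both boundary conditions away from these points. In particular, $u_0>0$ in $\Om_{\vp_0}$.

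The bounds just used are invariant under dilations. So every sequence $\lambda\to0$ has a subsequence along which $\lambda^{-1}\vp_0(\lambda\,\cdot)$ and $\lambda^{-1}u_0(\lambda\,\cdot)$ converge locally, in the same sense. The limits are an even function $\Phi$ with $|t|/C\le\Phi(t)\le C|t|$ and a function $U$ that solves \eqref{main} in $\Om_\Phi$ away from the origin.

The identity (A5) passes from $u_k$ to $u_0$ by dominated convergence. Moreover, $W(u_0,\cdot)$ is bounded, since $u_0(0)=0$ and $|\nabla u_0|\le1$. Therefore
\[
\int_{\{|x|<1\}}|x|^{-N-2}(x\cdot\nabla u_0-u_0)^2\,dx<\infty .
\]
By scaling, it follows that $x\cdot\nabla U=U$. So $U$ is homogeneous of degree one, and $\Phi(t)=\kappa|t|$ for some $\kappa>0$. The restriction of $U$ to the band $\Om_\Phi\cap\mathbb S^{N-1}$ is a positive Dirichlet eigenfunction with eigenvalue $N-1$. The first eigenvalue of the band is strictly increasing in $\kappa$, so $\kappa=\kappa_N$. Consequently,
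\begin{equation}\label{cone}
\lambda^{-1}\vp_0(\lambda t)\to\kappa_N|t|\quad\text{in }C^\infty_{loc}(\R\setminus\{0\})\quad\text{as }\lambda\to0. \qed
\end{equation}

\subsection*{Proof of Theorem~\ref{T2}}
Combine Propositions~\ref{rot} and~\ref{even} with the uniqueness statement in Theorem~\ref{T1}(i). \qed

\subsection*{Proof of Theorem~\ref{T3}}
Let $1\le m\le4$. Let $q_a=(B_a,\vp_a)$ be the point of $\cM$ with ratio $a$, and let $\cJ_a$ and $\mu_j(a)$ be the corresponding operator and eigenvalues. The operator $\cJ_a$ is analytic in $a$, and each $\mu_j$ is continuous by \eqref{minmax}.

\emph{Step 1: for each $j$, we have $\mu_j(a)<0$ for all small $a$.} Use polar coordinates $r=\varrho\cos\beta$, $t=\varrho\sin\beta$. The upper half of the Alt--Caffarelli cone is $\{0<\beta<\beta_0\}$, where $\cot\beta_0=\kappa_N$. On $\{\beta=\beta_0\}$ we have $H=m\tan\beta_0/\varrho$. Let
\[
f=\varrho^{-m/2}\,\chi(\log\varrho)\,g(\beta),\qquad g=(\cos\beta)^{-m},\qquad\chi\in C_c^\infty(\R).
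\]
Since $g'\cos^m\beta=m\tan\beta$, an integration by parts gives
\[
\int_0^{\beta_0}g'^2\cos^m\beta\,d\beta=m\,g(\beta_0)\tan\beta_0-\int_0^{\beta_0}\frac{m\,g}{\cos^2\beta}\,d\beta .
\]
The first term on the right cancels the boundary integral in $Q$. So, on the half cone,
\[
Q(f)=\int_\R\chi'^2\int_0^{\beta_0}g\,d\beta+\int_\R\chi^2\int_0^{\beta_0}\Bigl(\frac{m^2}4-\frac m{\cos^2\beta}\Bigr)g\,d\beta .
\]
The last integral is negative because $m\le4$. Choosing $\chi$ slowly varying and translating it, we obtain functions $f_1,\dots,f_j$ with disjoint supports and $Q(f_i)<0$.

Suppose that $\mu_j(a_k)\ge0$ along a sequence $a_k\to0$, and pass to a subsequence as in Theorem~\ref{T1}(iii). We first fix $\lambda$ small, using \eqref{cone}, and then take $k$ large. The functions $f_i(\cdot/\lambda)$ then vanish on $\Sigma_1$, and the form $Q$ of $\vp_{a_k}$ is negative on each of them. It is thus negative definite on their span. By \eqref{minmax}, $\mu_j(a_k)<0$, a contradiction.

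\emph{Step 2: an eigenvalue changes sign.} Fix $a_0\in(0,1)$ and choose $j$ with $\mu_j(a_0)>0$. At any zero of $\mu_j$, this eigenvalue is simple by Lemma~\ref{simple}. By the implicit function theorem, near such a zero $\mu_j$ is analytic and has an analytic family of eigenfunctions $e_a\in X^-$.

The interior of the zero set of $\mu_j$ is therefore open and closed in $(0,1)$, and hence empty. So the zeros of $\mu_j$ are isolated. By Step 1, $\mu_j$ changes sign at some $a_*\in(0,a_0)$.

\emph{Step 3: bifurcation.} For $B>0$ and positive $\psi\in X_2$, put
\[
\mathcal G_a(B,\psi)=\bigl(F(B,\psi),\ \psi(0)+\psi(2\pi)-2a\psi(\pi)\bigr)\in Y_2\times\R .
\]
Then $\mathcal G_a(q_a)=0$. The derivative $\mathcal L_a=D\mathcal G_a(q_a)$ maps $\R\times X_1$ isomorphically onto $Y_1\times\R$, by Proposition~\ref{nondeg}. On $X^-$ it acts as $\cJ_a$. We regard $e_a$ as an element of both $\R\times X_2$ and $Y_2\times\R$. Then $\mathcal L_{a_*}$ is Fredholm of index zero, and its kernel is spanned by $e_{a_*}$. By the symmetry of $\cJ_{a_*}$, the vector $e_{a_*}$ is not in its range.

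Let $\mathcal W$ be a closed complement of the kernel. For $y\in\mathcal W$ and $\gamma\in\R$, consider the equation
\[
s^{-1}\mathcal G_a\bigl(q_a+s(e_a+y)\bigr)=\gamma\,e_a .
\]
Its left-hand side extends smoothly to $s=0$, with value $\mathcal L_a(e_a+y)$. The map $(y,\gamma)\mapsto\mathcal L_{a_*}y-\gamma e_{a_*}$ is an isomorphism. So for $(a,s)$ near $(a_*,0)$ there is a unique small solution $(y(a,s),\gamma(a,s))$. It depends continuously on $(a,s)$, with $y(a,0)=0$ and $\gamma(a,0)=\mu_j(a)$.

Since $\mu_j$ changes sign at $a_*$, for every small $s\ne0$ there is $a(s)$ with $\gamma(a(s),s)=0$, and we can arrange that $a(s)\to a_*$ as $s\to0$. This gives zeros of $F$ whose profiles $\psi_s$ tend to $\vp_{a_*}$ in $X_2$. For small $s\ne0$, Lemma~\ref{simple} yields
\[
\psi_s(0)-\psi_s(2\pi)=s\bigl(2e_{a_*}(0)+o(1)\bigr)\ne0 .
\]
The critical points of $\vp_{a_*}$ are nondegenerate by Lemma~\ref{stab}, and $\psi_s$ is even about each point of $2\pi\Z$. Hence these points are exactly the local minimum points of $\psi_s$. As $a_0$ was arbitrary, the theorem follows. \qed

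\appendix
\section{Known results on free boundaries and nodal sets}\label{appA}

\begin{itemize}
\item[(A1)] The boundary of an exceptional domain is real analytic \cite{KN}. The roof function and the Jacobi fields are analytic up to the boundary \cite{MN}, and so they extend harmonically across it.

\item[(A2)] Let $u$ be a classical solution of the one-phase problem in the unit ball. Suppose that $\{u>0\}$ is the region above the graph of an $M$-Lipschitz function vanishing at the origin. Then, in the ball of radius $1/2$, the derivatives of order $k$ of this function are bounded in terms of $N$, $M$ and $k$. This is Caffarelli's $C^{1,\gamma}$ estimate \cite{Ca}, followed by the hodograph transformation of \cite{KN} and Schauder estimates.

\item[(A3)] (Serrin's corner lemma \cite[Lemma 1]{Se}.) Let $D$ be the part of a $C^2$ domain on one side of a hyperplane that contains the normal at a boundary point $P$. Let $v$ be positive and harmonic in $D$ near $P$, of class $C^2$ up to the boundary, with $v(P)=0$. Then, in every direction entering $D$ nontangentially at $P$, the first or the second derivative of $v$ is positive.

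\item[(A4)] Let $v(r,t)\not\equiv0$ be real analytic near $\overline S$, with $v_{rr}+v_{tt}+\frac mrv_r=0$. Its zero set in $\overline S$ is closed and semianalytic, of dimension at most one. It is therefore a locally finite graph, and each open edge lies either in $S$ or in $\partial S$ (see \cite{BM}). At a zero of $v$, the lowest order terms of the equation show that the leading Taylor polynomial is harmonic in $(r,t)$. Hence $v$ changes sign near each zero in $S$, and at least two edges leave it.

\item[(A5)] (Weiss' identity \cite{We}.) For a roof function $u$, extended by zero, put
\[
W(u,R)=R^{-N}\int_{\{|x|<R\}\cap\Om}(|\nabla u|^2+1)\,dx-R^{-N-1}\int_{\{|x|=R\}}u^2 .
\]
Then, for $0<R_1<R_2$,
\[
W(u,R_2)-W(u,R_1)=2\int_{\{R_1<|x|<R_2\}}|x|^{-N-2}(x\cdot\nabla u-u)^2\,dx .
\]
\end{itemize}

\section{A quotient of modified Bessel functions}\label{appB}

For $\rho>0$, the decaying solution of $g''+\frac mrg'=\rho^2g$ with $g(1)=1$ is
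\[
g_\rho(r)=r^{-(m-1)/2}\,\frac{K_{(m-1)/2}(\rho r)}{K_{(m-1)/2}(\rho)} .
\]
We put
\[
h(\rho):=-g_\rho'(1)=\frac{\rho\,K_{(m+1)/2}(\rho)}{K_{(m-1)/2}(\rho)}=\min_{g(1)=1}\int_1^\infty(g'^2+\rho^2g^2)\,r^m\,dr .
\]
The last expression shows that $h'(\rho)=2\rho\int_1^\infty g_\rho^2r^m\,dr>0$, that $h(0^+)=m-1$, and that $h(\rho)\to\infty$ as $\rho\to\infty$. So the equation $h=m$ has exactly one solution $\rho_*$. For $N\ge4$ this was shown in \cite{MWW} by means of an inequality for Bessel functions.

\end{document}
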